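# Where Kenig's spectral radius conjecture holds, and how badly it fails

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $D$ be the Laplace double-layer operator on the boundary of a bounded Lipschitz domain in $\mathbb R^d$, $d\ge2$. Kenig conjectured that its essential spectral radius on $L^2$ is below $1/2$. Colbrook and Sadeghi recently gave a computer-assisted counterexample, with spectral points slightly outside that disc. We determine exactly which complex numbers can lie in the $L^2$ essential spectrum: all except the real $\lambda$ with $|\lambda|\ge1/2$. We show that the essential spectral radius can be arbitrarily large on all $L^p$, $1<p<\infty$, simultaneously. In contrast, we prove that the conjectured bound holds on $H^s$, $1/4\le s\le3/4$, for every Lipschitz domain, although it fails for $s$ near $0$ and $1$. No computer assistance is used.

## 1. Introduction

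Throughout, $\Omega\subset\mathbb R^d$ is a bounded Lipschitz domain with connected boundary $\Gamma$ and outward normal $\mathbf n$, and

$$D\psi(X)=\frac1{|S^{d-1}|}\,\mathrm{p.v.}\!\int_\Gamma\frac{(X-Y)\cdot \mathbf n(Y)}{|X-Y|^d}\,\psi(Y)\,d\sigma(Y).$$

We write $D'$ for the transpose of $D$, $\sigma_e$ for the Fredholm essential spectrum, and $r$, $r_e$ for the spectral and essential spectral radii. Put

$$\mathcal U=\mathbb C\setminus\big((-\infty,-\tfrac12]\cup[\tfrac12,\infty)\big).$$

Kenig [11, Problem 3.2.12] conjectured that $D'$ has spectral radius below $1/2$ on the mean-zero space $L^2_0(\Gamma)$. This says that the Neumann series for $(\frac12\pm D')^{-1}$ converge in norm. It is equivalent to $r_e(D;L^2)<1/2$ [2].

### Previous results

- $D'-\lambda$ is invertible on $L^2_0$ for real $\lambda$ with $|\lambda|\ge1/2$ (Verchota [19], Escauriaza–Fabes–Verchota [9]; see also [1, Chapter 2]). Hence $\sigma_e(D;L^2)\subset\mathcal U$. Chang and Lee [4] locate the real spectrum on the Sobolev scale.
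- The conjectured bound holds for every Lipschitz domain in the energy space $H^{1/2}$ (Steinbach–Wendland [18]; the idea goes back to Poincaré, see [12]).
- On $L^2$ it holds for convex domains [10], for small Lipschitz character [14], and for Lipschitz polyhedra and curvilinear polyhedra [8, 2].
- The essential norm on $L^2$ can be arbitrarily large (Chandler-Wilde–Spence [3]). This gives no lower bound for the spectral radius. For elliptic systems there are $L^p$ counterexamples [15].
- The best negative result for the Laplacian is due to Colbrook and Sadeghi [7]. There is $\epsilon>0$ such that, for each $y\in[\frac12,\frac12+\epsilon)$ and each $d\ge2$, some domain has $\pm iy\in\sigma_e(D;L^2)$. Their graph has Lipschitz constant at most $27/2$, and their proof uses an interval-arithmetic certificate.

These results leave three questions open. Is there any universal bound for $r_e(D;L^2)$? Does the conjecture hold on some other $L^p$? Does it hold on any Sobolev space besides the energy space? We answer all three.

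### New results

**Theorem A.** For every $\Omega$ there is $\eta<\pi$ such that, for $0\le s\le1$,

$$\sigma(D;H^s(\Gamma)/\mathbb C)\subset\Big\{\lambda\in\mathcal U:\ \Big|\arg\frac{1+2\lambda}{1-2\lambda}\Big|\le|1-2s|\,\eta\Big\}.$$

In particular, $r(D;H^s/\mathbb C)<\frac12$ for $\frac14\le s\le\frac34$. For the other $s\in(0,1)$, we have $r(D;H^s/\mathbb C)<\frac12|\cot\pi s|$.

For $M>0$ and non-real $\lambda$, put

$$\nu=\frac{\pi}{2\arctan M},\qquad k=-\frac1{2\lambda},\qquad c=\sqrt{1-k^2},\qquad\gamma=\operatorname{Im}c,$$

with either square root. Consider the condition

$$\nu^2-1<4(\operatorname{Im}k)^2+\frac{4\gamma^2|k|^2}{|k|^2+\nu^2}.\tag{1}$$

**Theorem B.** Let $d\ge2$ and $M>0$. There is a domain $\Omega\subset\mathbb R^d$ whose boundary is smooth except at one point, near which it is a graph with Lipschitz constant at most $M$, with the following properties.

(a) Every non-real $\lambda$ satisfying (1) lies in $\sigma_e(D;L^p)$ for all $1<p\le2$. In particular, so does $iy$ for real $|y|\le(\nu^2-1)^{-1/2}$.

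(b) For real $|y|\le(2\nu^2-2)^{-1/2}$, we have $iy\in\sigma_e(D;L^p)$ for all $1<p<\infty$.

(c) Given one non-real $\lambda_0$ satisfying (1), the domain can be chosen so that also $\lambda_0\in\sigma_e(D;H^s)\cap\sigma_e(D;H^{1-s})$ for all sufficiently small $s>0$.

As $M\to\infty$, $(\nu^2-1)^{-1/2}\sim\frac12\sqrt{\pi M}$. Thus there is no universal bound on any $L^p$. Already $M=1$ gives $r_e(D;L^2)\ge1/\sqrt3$.

**Corollary C.** In each dimension $d\ge2$, the union of $\sigma_e(D;L^2)$ over all $\Omega$ is exactly $\mathcal U$. Every compact subset of $\mathcal U$ lies in $\sigma_e(D;L^2)$ for a single $\Omega$.

*Proof.* Let $E\subset\mathcal U$ be a compact neighbourhood of the given compact set. For non-real $\lambda\in E$, the number $k$ stays a positive distance from $[-1,1]$. Hence both $|k|$ and

$$2(\operatorname{Im}k)^2+2\gamma^2=|k|^2+|1-k^2|-1$$

have positive lower bounds. Since $\nu\to1$ as $M\to\infty$, condition (1) holds for all these $\lambda$ once $M$ is large. Apply Theorem B(a) and the closedness of $\sigma_e$. The opposite inclusion is the result of [19, 9] quoted above. ∎

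### Method and credit

The starting point is the key idea of Le and Cools [13] for the magnetic field integral equation. The Calderón identities make twice the double-layer operator a contraction in the inner product defined by the single layer, with no compactness needed. We use the scalar form of this idea, found in [18], twice.

For Theorem A, it shows that the imaginary powers of $(\frac12+D')(\frac12-D')^{-1}$ are unitary in the energy space. We then interpolate their spectral radii, in the spirit of Stafney [17] and Ransford [16].

For Theorem B, it gives a resolvent bound independent of the fine structure of the boundary. This lets us refine a graph repeatedly with a fixed ratio of scales.

From [7] we take the scheme of refining a periodic graph, following a two-component state and measuring its growth by a Hermitian form. Inserting rescaled graphs near one point comes from [3, 7]. The new ingredient is to use ripples of small amplitude. Growth is then governed by an explicit ordinary differential operator in the slope angle.

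## 2. Proof of Theorem A

Let $X_s$ be the mean-zero subspace of $H^{-s}(\Gamma)$, for $0\le s\le\frac12$. Let $S$ be the single-layer operator and $Q$ the hypersingular operator. We use these standard facts [19, 1, 18].

- $X_s=[X_0,X_{1/2}]_{2s}$ by complex interpolation, and the dual of $X_s$ is $H^s/\mathbb C$.
- $S:X_s\to H^{1-s}/\mathbb C$ is an isomorphism.
- $\|\phi\|_S^2=\langle S\phi,\bar\phi\rangle$ defines an equivalent norm on $X_{1/2}$, and $Q$ is coercive on $H^{1/2}/\mathbb C$.
- The Calderón identities $DS=SD'$ and $D'^2=\frac14-QS$ hold.

Consequently $D$ on $H^s/\mathbb C$, $D$ on $H^{1-s}/\mathbb C$ and $D'$ on $X_s$ have the same spectrum and the same essential spectrum. Moreover, $D'$ is self-adjoint for $\|\cdot\|_S$, and for some $c_0>0$

$$\|D'\phi\|_S^2=\tfrac14\|\phi\|_S^2-\langle QS\phi,S\bar\phi\rangle\le(\tfrac14-c_0)\|\phi\|_S^2.$$

So $\sigma(D';X_{1/2})\subset(-\frac12,\frac12)$. By [19, 9], $\sigma(D';X_0)$ is a compact subset of $\mathcal U$.

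Outside the union of these two spectra, the two resolvents agree on $X_0$ and hence interpolate. Thus $\sigma(D';X_s)$ lies in that union. For any function holomorphic on $\mathcal U$, one contour integral therefore defines the corresponding function of $D'$ consistently on all $X_s$.

The map $\zeta(\lambda)=\log\frac{1+2\lambda}{1-2\lambda}$ sends $\mathcal U$ conformally onto the strip $|\operatorname{Im}\zeta|<\pi$. Let $\eta<\pi$ be the maximum of $|\operatorname{Im}\zeta|$ on $\sigma(D';X_0)$, and put $U_\pm=\exp(\pm i\zeta(D'))$.

The operators $U_\pm$ are unitary on $X_{1/2}$, and their spectral radii on $X_0$ are at most $e^\eta$. Interpolating the norms of their powers gives $r(U_\pm;X_s)\le e^{(1-2s)\eta}$. By the spectral mapping theorem, $|\operatorname{Im}\zeta|\le(1-2s)\eta$ on $\sigma(D';X_s)$. This is the stated inclusion.

Finally, if $\zeta(\lambda)=2x+2iy$, then

$$|2\lambda|^2=|\tanh(x+iy)|^2=\frac{\sinh^2x+\sin^2y}{\sinh^2x+\cos^2y}.$$

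This is less than $1$ when $|y|<\pi/4$, and it is always at most $\max(1,\tan^2y)$. Both radius bounds follow, because the spectrum is compact. ∎

## 3. Periodic graphs

Fix $M$ and a non-real $k$. In Sections 3–5, $\|\cdot\|$ is the $L^2$ norm on $\mathbb T=\mathbb R/2\pi\mathbb Z$ with normalised measure, and $\langle\cdot\rangle$ is the mean. For mean-zero $\phi$, put $\|\phi\|_{(s)}^2=\sum_{j\ne0}|j|^{2s}|\hat\phi(j)|^2$.

Let $f$ be smooth and real, with $2\pi$-periodic slope $m=f'$. Put $z(x)=x+if(x)$. For periodic $\phi$, define

$$C_f\phi(x)=\frac1\pi\,\mathrm{p.v.}\!\int_{\mathbb R}\frac{\phi(y)\,dy}{z(x)-z(y)},$$

with symmetric truncation at $x$ and at infinity. Define operators with real kernels by

$$C_f=R^1_f-iR_f^2,\qquad z'C_f=T_f+iK_f.$$

With $R_f=(R_f^1,R_f^2)$, we have

$$P(m)R_f=(T_f,-K_f),\qquad P(m)=\begin{pmatrix}1&m\\-m&1\end{pmatrix}.$$

The operator $K_f$ is $2D'$ for the region below the graph, acting on densities with respect to $dx$.

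Let $\mathcal H$ be the periodic Hilbert transform, so that $\mathcal H\cos=\sin$ and $\mathcal H\sin=-\cos$. Summing over periods gives

$$z'C_f\phi=\mathcal H\phi+\frac1\pi\,\partial_x\!\int_0^{2\pi}G(x,y)\phi(y)\,dy,\qquad G=\log\frac{\sin\frac{z(x)-z(y)}{2(1+i\langle m\rangle)}}{\sin\frac{x-y}2}.\tag{2}$$

The quotient is smooth, nonvanishing and doubly periodic. Its logarithm is defined by deforming $f$ linearly to $\langle m\rangle x$. Thus $K_f$ has a smooth kernel, and $T_f\phi$ and $K_f\phi$ have mean zero.

For $0<\ell\le1$, let $\mathcal F(\ell)$ be the set of smooth real periodic $f$ with

$$|f'|\le M,\qquad|f''|\le\ell^{-1},\qquad|f'''|\le\ell^{-2}.$$

From now until the end of Section 5, constants $C$ are independent of $f$ and $\ell$.

**Lemma 1.** Let $f\in\mathcal F(\ell)$.

1. $C_f$ and its truncations to $|x-y|>\rho$, $0<\rho\le\pi$, are bounded on $L^p(\mathbb T)$ for $1<p<\infty$. The bounds depend only on $M$ and $p$.
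2. $\|(K_f\phi)'\|\le C\ell^{-1}\|\phi\|$ and $\|(T_f\phi)'\|\le C(\|\phi'\|+\ell^{-1}\|\phi\|)$.
3. $\|K_f\phi\|_{(-1)}\le C\|\phi\|_{(-1)}$ for mean-zero $\phi$. If $\tilde f$ is smooth and periodic with $|\tilde f'|\le M$, then $\|(K_{\tilde f}-K_f)\phi\|_{(-1)}\le C\|\tilde f-f\|_\infty\|\phi\|$.
4. For smooth mean-zero $e$, the equation $(I+kK_f)\psi=e$ has a unique smooth mean-zero solution, and
$$\|\psi\|\le C\big(\|e\|+\ell^{-1/2}\|e\|_{(-1/2)}\big).$$

*Proof.* (1) On $|x-y|\le\pi$, this is the Coifman–McIntosh–Meyer theorem [6] that truncated Cauchy integrals on Lipschitz graphs are uniformly $L^p$-bounded. On the remainder, the kernel is $\frac1{\pi(x-y)}+O(|x-y|^{-2})$, because $f$ has oscillation at most $\pi M$.

(2) For $|x-y|\le\pi$, write $G=\log\frac{z(x)-z(y)}{x-y}+G_1$. Then $\partial_x^2G_1=O(\ell^{-1})$. The second $x$-derivative of the first term is $O(\ell^{-2})$, which we use for $|x-y|\le\ell$. It also equals $z''(x)/(z(x)-z(y))+O(|x-y|^{-2})$, which we use for $|x-y|>\ell$. Schur's test and part 1 give the bound for $K_f$.

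Integration by parts gives $(C_f\phi)'=z'C_f((\phi/z')')$. This gives the bound for $T_f$.

(3) Integration by parts in (2) gives $K_f(\psi')=(K^\sharp\psi)'$. Here the kernel of $K^\sharp$ is the imaginary part of the kernel of $\psi\mapsto C_f(z'\psi)$. With $h=\tilde f-f$, differentiation of (2) along $f+\xi h$ gives

$$(K_{\tilde f}-K_f)\phi=\partial_x\int_0^1\big(hR^1_{f+\xi h}\phi-R^1_{f+\xi h}(h\phi)\big)\,d\xi .$$

Both bounds now follow from part 1.

(4) For smooth mean-zero $\phi$, consider on the cylinder $\mathbb C/2\pi\mathbb Z$ the potential

$$U_\phi(Z)=\frac1\pi\int_0^{2\pi}\log\Big|\sin\frac{Z-z(y)}2\Big|\,\phi(y)\,dy.$$

It is bounded, and its gradient decays exponentially. Its upward normal derivatives from above and below the graph, per unit $dx$, are $\pm\phi-K_f\phi$.

Put $[\phi,\psi]=-\int_0^{2\pi}\phi\,\overline{U_\psi\circ z}\,dx$. By Green's formula, the Dirichlet energies of $U_\phi$ above and below the graph are $[(I\mp K_f)\phi,\phi]$. Both are nonnegative. So $[\cdot,\cdot]$ is an inner product in which $K_f$ is symmetric and has norm at most $1$.

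Next, $[\phi,\phi]=\frac12\int|\nabla U_\phi|^2$ is comparable to $\|\phi\|_{(-1/2)}^2$, with constants depending only on $M$. Indeed, $\|\nabla U_\phi\|_{L^2}$ is the norm of the functional $U\mapsto2\int\phi\,(U\circ z)\,dx$ on finite-energy functions. The vertical shear that flattens the graph changes energies by a bounded factor, and the flat case is a Fourier computation.

Since $k$ is non-real, $(I+kK_f)\psi=e$ therefore implies

$$\|\psi\|_{(-1/2)}+\|K_f\psi\|_{(-1/2)}\le C\|e\|_{(-1/2)}.$$

The Fredholm alternative gives unique solvability. By part 2,

$$\|K_f\psi\|\le\|K_f\psi\|_{(-1/2)}^{2/3}\|K_f\psi\|_{(1)}^{1/3}\le C\big(\ell^{-1/2}\|e\|_{(-1/2)}\big)^{2/3}\|\psi\|^{1/3}.$$

Insert this in $\|\psi\|\le\|e\|+|k|\|K_f\psi\|$ and apply Young's inequality. ∎

Define the **state** $v=(\alpha,\beta):\mathbb T\to\mathbb C^2$ of $f\in\mathcal F(\ell)$ by

$$(I+kK_f)\beta=-f',\qquad\alpha=1+kT_f\beta.$$

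Its components are the tangential and mean normal fields in a transmission problem with applied field $\mathbf e=(1,0)$. Since $\langle\alpha\rangle=1$, the definition and Lemma 1(2) give

$$v=P(m)(\mathbf e+kR_f\beta),\qquad\|v\|\ge1,\qquad\|v'\|\le C\ell^{-1}\|v\|.\tag{3}$$

Our aim is to make $v$ arbitrarily large while keeping $|f'|\le M$.

## 4. One small ripple

### The cell problem

In this section $m\in[-M,M]$ and $v=(\alpha,\beta)\in\mathbb C^2$ are constants. For small real $t$, let

$$g(\theta)=m\theta+t(1+m^2)\sin\theta .$$

We seek a periodic $v^*=(\alpha^*,\beta^*)$ with

$$v^*=P(g')\big(P(m)^{-1}v+kR_g\beta^*\big).\tag{4}$$

In components, this reads

$$\alpha^*=\alpha+t(m\alpha+\beta)\cos\theta+kT_g\beta^*,\qquad\beta^*=\beta+t(m\beta-\alpha)\cos\theta-kK_g\beta^*.$$

For this graph, the argument of the upper sine in (2) is $\frac{\theta-y}2+\frac t2(m+i)(\sin\theta-\sin y)$. Hence $G$ is smooth in all variables and parameters, and

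$$G=\tfrac t2(m+i)(\cos\theta+\cos y)+O(t^2).$$

It follows that

$$T_g\phi=\mathcal H\phi-tm\langle\phi\rangle\sin\theta+O(t^2),\qquad K_g\phi=-t\langle\phi\rangle\sin\theta+O(t^2),$$

where the remainders have smooth kernels.

For small $t$, a Neumann series therefore solves (4). We obtain $v^*=A(m,t,\theta)v$ with a smooth matrix $A$, and

$$\beta^*=\beta+t\big[(m\beta-\alpha)\cos\theta+k\beta\sin\theta\big]+O(t^2|v|),$$

$$\alpha^*=\alpha+t\big[(m\alpha+c^2\beta)\cos\theta-k\alpha\sin\theta\big]+O(t^2|v|).$$

Put $Jv=(c^2\beta,-\alpha)$ and $Zv=(-\alpha,\beta)$. Then

$$A=I+t\big[(mI+J)\cos\theta+kZ\sin\theta\big]+O(t^2),\qquad\langle A\rangle_\theta=I.\tag{5}$$

The second identity is exact, because $T_g$ and $K_g$ produce mean-zero functions.

Let $V(m,v)$ be real, smooth for $v\ne0$, and positively homogeneous of degree $q$ in $v$. Define $\mathcal LV(m,v)$ as the coefficient of $t^2$ in

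$$V\big(m+t(1+m^2),\,v+t(mv+Jv)\big)+V(m,\,v+tkZv).$$

Taylor's formula and (5) give

$$\big\langle V(g',Av)\big\rangle_\theta=V(m,v)+\tfrac{t^2}2\mathcal LV(m,v)+O(|t|^3|v|^q).\tag{6}$$

The linear Taylor term vanishes exactly, since the increments of both $m$ and $v$ have mean zero.

### A function that grows on average

We treat two cases.

- **Case I:** $q=2$, and (1) holds.
- **Case II:** $q=1$, $k=i\tau$ with $\tau$ real, and $1+2\tau^2>\nu^2$.

**Lemma 2.** In either case there are $M_1\in(0,M)$, $\kappa>0$, a real $w\in C_c^\infty(-M_1,M_1)$, and $V$ as above, such that for $v\ne0$ and $|m|\le M_1$,

$$V(0,v)>0,\qquad w(m)^2\mathcal LV(m,v)-\kappa V(m,v)>0.$$

*Proof.* The hypotheses are strict inequalities. So we can choose $\omega_0<\arctan M$ such that they still hold with $\nu$ replaced by $\nu_0=\pi/(2\omega_0)$.

*Step 1: change of variables.* Write $m=\tan\omega$ and $V=(\cos\omega)^{q-1}W(\omega,v)$. Put $u=t/(1+tm)$. The identity

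$$1+i\big(m+t(1+m^2)\big)=(1+im)(1+tm)(1+iu)$$

shows that the first term in the definition of $\mathcal LV$ equals $(\cos\omega)^{q-1}(1+tm)\Phi(u)$, where

$$\Phi(u)=(1+u^2)^{(1-q)/2}\,W(\omega+\arctan u,\,v+uJv).$$

The $t^2$-coefficient of $(1+tm)\Phi(t/(1+tm))$ is the $u^2$-coefficient of $\Phi$.

Since $c\neq0$, we may use the coordinates $v_\pm=\alpha\mp ic\beta$. They satisfy

$$(Jv)_\pm=\pm ic\,v_\pm,\qquad(Zv)_\pm=-v_\mp .$$

*Step 2: Case II.* Here $c$ is real and $c^2=1+\tau^2$. For the norm $|v|_*^2=|v_+|^2+|v_-|^2$,

$$|v+uJv|_*^2=(1+c^2u^2)|v|_*^2,\qquad|v+tkZv|_*^2=(1+\tau^2t^2)|v|_*^2.$$

So on functions $W=h(\omega)|v|_*$, the operator $\mathcal L$ acts as

$$\mathcal Mh=\tfrac12h''+(\tfrac12+\tau^2)h.$$

The function $h=\cos\nu_0\omega$ is an eigenfunction, with eigenvalue $\Lambda=\frac12(1+2\tau^2-\nu_0^2)>0$.

*Step 3: Case I.* Take $W=h_+(\omega)|v_+|^2+h_-(\omega)|v_-|^2$. Since $|1\pm icu|^2=1\mp2\gamma u+|c|^2u^2$, the operator $\mathcal L$ acts on $h=(h_+,h_-)$ as

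$$(\mathcal Mh)_\pm=\tfrac12h_\pm''\mp2\gamma h_\pm'+(|c|^2-\tfrac12)h_\pm+|k|^2h_\mp .$$

Impose Dirichlet conditions at $\pm\omega_0$. For large $B$, the resolvent $(B-\mathcal M)^{-1}$ on continuous functions is compact and positive, as one sees by expanding in the coupling term. It dominates the uncoupled resolvent, which has the positive eigenfunction $(e^{\pm2\gamma\omega}\cos\nu_0\omega)_\pm$. Its spectral radius is therefore positive.

The Krein–Rutman theorem gives $h\ge0$, $h\ne0$, with $\mathcal Mh=\Lambda h$ and $\Lambda$ real. Neither component vanishes identically, since $k\ne0$. By the maximum principle and Hopf's lemma, both components are positive inside the interval and have simple zeros at its ends.

We claim that $\Lambda>0$. Write $h_\pm=h_0e^{\pm\xi}$. Then $\xi$ is smooth on the closed interval, and $h_0$ has simple zeros at the ends. Divide the two equations by $h_\pm$ and average them. Using $|c|^2+|k|^2=1+2\gamma^2+2(\operatorname{Im}k)^2$, we find

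$$\Lambda=\frac{h_0''}{2h_0}+\frac12+2(\operatorname{Im}k)^2+\frac12(\xi'-2\gamma)^2+|k|^2(\cosh2\xi-1).\tag{7}$$

Let $\psi$ be $\cos\nu_0\omega$, normalised in $L^2(-\omega_0,\omega_0)$. Integration by parts gives

$$\int\psi^2\frac{h_0''}{h_0}=\int\Big(\psi\frac{h_0'}{h_0}-\psi'\Big)^2-\int\psi'^2\ge-\nu_0^2.$$

Put $X^2=\int\psi^2(\xi'-2\gamma)^2$ and $Y^2=\int\psi^2\xi^2$. Since $|\int\psi^2\xi'|=2|\int\psi\psi'\xi|\le2\nu_0Y$, we have $2|\gamma|\le X+2\nu_0Y$. By Cauchy–Schwarz,

$$4\gamma^2\le\big(\tfrac12X^2+2|k|^2Y^2\big)\big(2+2\nu_0^2/|k|^2\big).$$

Now integrate (7) against $\psi^2$ and use $\cosh2\xi-1\ge2\xi^2$. This gives

$$\Lambda\ge\frac{1-\nu_0^2}2+2(\operatorname{Im}k)^2+\frac{2\gamma^2|k|^2}{|k|^2+\nu_0^2}>0.$$

*Step 4: the endpoints.* In both cases, extend $h$ beyond $\pm\omega_0$ by its differential equation. Replace each component $h_i$ by $h_i+ah_i^2$, with $a>0$ small. On $[-\omega_0,\omega_0]$ the components of $h$ are comparable, so

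$$\big(\mathcal M(h+ah^2)\big)_i=\Lambda h_i+a\big(h_i'^2+O(h_i)\big)\ge\tfrac\Lambda2h_i+ah_i'^2>0.$$

Let $V$ be the resulting function, and put $M_0=\tan\omega_0$. Then $V(0,v)>0$. Since the zeros are simple, there is $M_1\in(M_0,M)$ such that $\mathcal LV>0$ for $|m|\le M_1$ and $V<0$ for $M_0<|m|\le M_1$.

Choose $w$ equal to $1$ on $[-M_0,M_0]$. On that interval, the required inequality holds for small $\kappa$ by compactness and homogeneity. For $M_0<|m|\le M_1$, it holds because $w^2\mathcal LV\ge0$ and $-\kappa V>0$. ∎

Take $t=\delta w(m)$, and abbreviate

$$b(m)=\delta w(m)(1+m^2),\qquad A(m,\theta)=A(m,\delta w(m),\theta).$$

By compactness, $w^2\mathcal LV-\kappa V$ is bounded below by a positive multiple of $|v|^q$. So (6) shows that, for each sufficiently small $\delta>0$, there are $a_1,a_2>0$ with

$$\big\langle V\big(m+b(m)\cos\theta,\,A(m,\theta)v\big)\big\rangle_\theta\ge(1+a_1)V(m,v)+a_2|v|^q\qquad(|m|\le M_1).\tag{8}$$

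## 5. Iterating the ripple

Let $f\in\mathcal F(\ell)$, with $1/\ell$ an integer and with slope $m=f'$ satisfying $|m|\le M_1$. Fix a smooth probability density $\mu$ supported in $[-1,1]$, and let $\mu_\varepsilon=\varepsilon^{-1}\mu(\cdot/\varepsilon)$. For a large integer $N$, put

$$\varepsilon=\ell/N,\qquad\tilde b=\mu_\varepsilon*(b\circ m),\qquad\tilde f(x)=f(x)+\varepsilon\,\tilde b(x)\sin(x/\varepsilon).$$

Then $|\tilde b^{(j)}|\le C\delta\varepsilon^{-j}$ for $j\le3$, and

$$|\tilde b-b\circ m|+\varepsilon|\tilde b'|+\varepsilon^2|\tilde b''|\le C/N,\qquad\tilde f'=m+b(m)\cos(x/\varepsilon)+O(1/N).\tag{9}$$

For small $\delta$ and large $N$, with thresholds independent of $f$ and $\ell$, we have

$$\tilde f\in\mathcal F(\varepsilon),\qquad|\tilde f'|\le M_1.$$

The bounds on $\tilde f''$ and $\tilde f'''$ follow from those on $\tilde b$. For the slope, choose $a>0$ with $\operatorname{supp}w\subset[-M_1+2a,M_1-2a]$. Where $|m|\le M_1-a$, use (9). Where $|m|>M_1-a$, the function $\tilde b$ vanishes locally once $1/N<a$.

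Fix such a $\delta$ for which (8) also holds. Let $v=(\alpha,\beta)$ and $\tilde v=(\tilde\alpha,\tilde\beta)$ be the states of $f$ and $\tilde f$.

**Lemma 3.** With $C$ independent of $f$, $\ell$ and $N$,

$$\|\tilde v-A(m,\cdot/\varepsilon)v\|\le CN^{-1/6}\|v\|.$$

*Proof.* Let $B(x,\theta)$ be the second component of $A(m(x),\theta)v(x)$. By (5),

$$B(x,\theta)=\beta(x)+\partial_\theta\Psi(x,\theta),$$

with $\Psi$ periodic and of mean zero in $\theta$. Both $B$ and $\Psi$ are linear in $v(x)$, with coefficients smooth in $(m(x),\theta)$. Put $\phi(x)=B(x,x/\varepsilon)$ and $g_x(\theta)=m(x)\theta+b(m(x))\sin\theta$.

*Step 1: separation of scales.* We prove

$$\big\|C_{\tilde f}\phi-C_f\beta-[C_{g_x}B(x,\cdot)](x/\varepsilon)\big\|\le CN^{-1/3}\|v\|.\tag{10}$$

Dilate so that $\varepsilon=1$, keeping norms as averages over a period. Then $|m'|\le1/N$, and $\|v'\|\le C\|v\|/N$ by (3). Write $y=x+u$, and split all three integrals at $|u|=\rho:=N^{1/3}$.

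Each near part has the form $-\frac1\pi\,\mathrm{p.v.}\!\int_{-\rho}^\rho F_i(x,u)\,du/u$, where respectively

$$F_1=\frac{B(x+u,x+u)}{\int_0^1(1+i\tilde f'(x+\xi u))\,d\xi},\quad F_2=\frac{\beta(x+u)}{\int_0^1(1+if'(x+\xi u))\,d\xi},\quad F_3=\frac{B(x,x+u)}{\int_0^1(1+ig_x'(x+\xi u))\,d\xi}.$$

All denominators have modulus at least $1$ and bounded $u$-derivatives. By (9), the first and third denominators differ by $O((1+|u|)/N)$, and so do their $u$-derivatives. The corresponding numerators and their $u$-derivatives differ in $L^2(dx)$ by at most $C(1+|u|)\|v\|/N$. Also $\|\partial_uF_2\|\le C\|v\|/N$. Hence

$$\|\partial_u(F_1-F_2-F_3)(\cdot,u)\|\le C\rho\|v\|/N\qquad(|u|\le\rho).$$

Pair $u$ with $-u$ and apply Minkowski's inequality. The near parts contribute at most $C\rho^2\|v\|/N$ to (10).

In the far parts, the kernels of $C_{\tilde f}$ and $C_f$ differ by $O(u^{-2})$, since $|\tilde f-f|\le C$. Replacing one by the other costs $C\|v\|/\rho$. Next,

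$$\phi(y)-\beta(y)=\frac d{dy}\Psi(y,y)-(\partial_x\Psi)(y,y).$$

The far part of $C_f$ applied to the first term has norm at most $C\|v\|/\rho$, by integration by parts. Applied to the second term, it has norm at most $C\|v\|/N$, by Lemma 1(1).

Finally, the kernel of $C_{g_x}$ is $-1/(\pi(1+im(x))u)+O(u^{-2})$. Its odd leading term annihilates the constant $\beta(x)$, and $\partial_\theta\Psi$ is again integrated by parts. So this far part is $O(|v(x)|/\rho)$.

The total is at most $C(\rho^2/N+1/\rho)\|v\|$, which proves (10). The same proof applies to the conjugate kernels, so (10) also holds for the vector operators $R$. We now undo the dilation.

*Step 2: an approximate solution.* Put

$$\beta^a=\beta+\varepsilon\frac d{dx}\Psi(x,x/\varepsilon).$$

This function has mean zero, and

$$\|\beta^a-\phi\|\le C\|v\|/N,\qquad\|\beta^a-\beta\|_{(-1)}\le C\varepsilon\|v\|.$$

By (3), $\mathbf e+kR_f\beta=P(m)^{-1}v$. Combining this with (10), (9) and the cell equation (4) gives

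$$\big\|P(\tilde f')(\mathbf e+kR_{\tilde f}\beta^a)-A(m,\cdot/\varepsilon)v\big\|\le CN^{-1/3}\|v\|.\tag{11}$$

Let $e=-\tilde f'-(I+kK_{\tilde f})\beta^a$ be the residual. The second component of (11) shows that $\|e\|\le CN^{-1/3}\|v\|$. We also have the exact identity

$$e=-(\tilde f-f)'-k(K_{\tilde f}-K_f)\beta-(I+kK_{\tilde f})(\beta^a-\beta).$$

By Lemma 1(3) and $\|v\|\ge1$, this gives $\|e\|_{(-1)}\le C\varepsilon\|v\|$. Interpolating the two bounds,

$$\|e\|_{(-1/2)}\le C\varepsilon^{1/2}N^{-1/6}\|v\|.$$

*Step 3: the exact solution.* We have $(I+kK_{\tilde f})(\tilde\beta-\beta^a)=e$ and $\tilde f\in\mathcal F(\varepsilon)$. Lemma 1(4) gives $\|\tilde\beta-\beta^a\|\le CN^{-1/6}\|v\|$. The lemma follows from (11), Lemma 1(1), and (3) applied to $\tilde f$. ∎

**Proposition 4.** In Cases I and II there are smooth periodic $f_j$, with $|f_j'|\le M_1<M$, whose states satisfy

$$\|\beta_j\|_{L^p}\to\infty\qquad\text{for every }p\in(1,\infty)\text{ with }p\ge q.$$

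In Case I there is also $s_0\in(0,\frac14]$ such that

$$\|\beta_j\|^{1+s}\|\beta_j'\|^{-s}\to\infty\qquad(0<s<s_0).\tag{12}$$

*Proof.* Put $\mathcal E(f)=\langle V(f',v)\rangle$ and

$$Y(x,\theta)=V\big(m(x)+b(m(x))\cos\theta,\,A(m(x),\theta)v(x)\big).$$

We have $|\partial_mV|\le C|v|^q$ and $|\nabla_vV|\le C|v|^{q-1}$. So Lemma 3 and (9) give

$$|\mathcal E(\tilde f)-\langle Y(x,x/\varepsilon)\rangle|\le CN^{-1/6}\|v\|^q.$$

By (3), $\langle\sup_\theta|\partial_xY|\rangle\le C\ell^{-1}\|v\|^q$. Freezing $x$ on each interval of length $2\pi\varepsilon$, we may replace $Y(x,x/\varepsilon)$ by its $\theta$-mean at a cost of $C\|v\|^q/N$. Then (8) yields

$$\mathcal E(\tilde f)\ge(1+a_1)\mathcal E(f)+a_2\|v\|_{L^q}^q-CN^{-1/6}\|v\|^q.$$

Thus $\mathcal E(\tilde f)\ge(1+a_1)\mathcal E(f)$ for large $N$. In Case II we let $N$ depend on $f$. In Case I the two norms coincide, so one fixed $N$ works for every $f$.

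Start with $f_0=0$ and $\ell=1$. Then $v_0=\mathbf e$, so $\mathcal E(f_0)>0$. Iterating and using $V\le C|v|^q$, we obtain

$$\|v_j\|_{L^q}^q\ge c_0(1+a_1)^j$$

for some $c_0>0$. By Lemma 1(1), $\|v_j\|_{L^p}\le1+C_p\|\beta_j\|_{L^p}$. This proves the first assertion.

In Case I, $f_j\in\mathcal F(N^{-j})$. So (3) gives $\|\beta_j'\|\le CN^j\|\beta_j\|$ for large $j$. Hence (12) holds whenever $N^s<(1+a_1)^{1/2}$. ∎

## 6. Proof of Theorem B

Put $n=d-1$. Suppose a domain lies locally below the graph of $F:\mathbb R^n\to\mathbb R$. Represent a surface density $\psi$ by $\phi$, where $\psi\,d\sigma=\phi\,dx$. Then $2D'$ becomes the operator $\mathcal K_F$ with kernel

$$\mathcal K_F(x,y)=\frac2{|S^{d-1}|}\,\frac{\nabla F(x)\cdot(x-y)-F(x)+F(y)}{\big(|x-y|^2+(F(x)-F(y))^2\big)^{d/2}}.$$

Accordingly, $I+k\mathcal K_F$ represents $2k(D'-\lambda)$.

Fix $\chi\in C_c^\infty((-2,2)^n)$ with $0\le\chi\le1$ and $\chi=1$ on $[-1,1]^n$. Put $\chi_L=\chi(\cdot/L)$. Periodic functions are regarded as functions of $x_1$.

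**Lemma 5.** Let $f$ be smooth and periodic, with state $(\alpha,\beta)$. Let $F(x)=f(x_1)$. For $L\geq1$ and $1<p<\infty$,

$$(I+k\mathcal K_F)(\chi_L\beta)=-\chi_Lf'+e_L,\qquad\|e_L\|_{L^p(\mathbb R^n)}\le C_{f,p}\,L^{n/p-1/2}.$$

*Proof.* Put $u=x-y$. Then

$$|\mathcal K_F(x,y)|\le C|u_1||u|^{-d},\qquad|\partial_{y_1}\mathcal K_F(x,y)|\le C|u|^{-d}.$$

Integrating the kernel over $y_2,\dots,y_n$ gives exactly the kernel of $K_f$ on the line. Split the integral at $|u_1|=\rho:=\sqrt L$.

On $|u_1|\le\rho$, replace $\chi_L(y)$ by $\chi_L(x)$. By Minkowski's inequality, the $L^p$ error is at most

$$CL^{n/p-1}\int_{|u_1|\le\rho}|u_1||u|^{-n}\,du\le C\rho L^{n/p-1}.$$

Write $\beta=\Psi'$ with $\Psi$ periodic. Integration by parts in the omitted one-dimensional tail shows that the remaining near term is $\chi_L\,(K_f\beta+O(1/\rho))$.

On $|u_1|>\rho$, write $\chi_L\beta=\partial_1(\chi_L\Psi)-\Psi\,\partial_1\chi_L$. The first term contributes $O(L^{n/p}/\rho)$, by integration by parts and the kernel bounds.

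For the second term, note that $|u|^{-n}\mathbf 1_{|u|>1}$ lies in every Lebesgue space with exponent above $1$. Young's inequality bounds the contribution by $CL^{n/p_1-1}$, for any $p_1\in(1,p)$. Choose $p_1$ so that $n/p_1\le n/p+\frac12$. ∎

### The domain

Choose a countable dense subset of the non-real $\lambda$ satisfying (1), containing $\lambda_0$ if one is prescribed. Use Case I for these. Also choose a countable dense subset of $\{iy:0<|y|<(2\nu^2-2)^{-1/2}\}$, and use Case II for these.

For each chosen $\lambda$ and each $j\ge2$, take $f_j$ and $\beta_j$ from Proposition 4. Subtract a constant so that $|f_j|\le\pi M$. By Lemma 5, choose $L\ge2\pi$ such that

$$\|e_L\|_{L^p}\le L^{n/p-1/4}\qquad\text{for }p\in I_j:=[1+1/j,\,j].$$

By Hölder's inequality it suffices to arrange this at the two endpoints of $I_j$.

Next take $L'\gg L$. For large $L'$, the compactly supported function $f_j(x_1)\chi(x/L')$ has Lipschitz constant at most $M$, because $M_1<M$. We call its graph a *patch*. One further lower bound on $L'$ is imposed below.

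Start from a smooth bounded convex domain in $\{x_d<0\}$ whose boundary contains $[-2,2]^n\times\{0\}$. Enumerate the patches. In the flat part of the boundary, choose small disjoint closed cubes converging to the origin. Replace each cube by a translated and dilated copy of the corresponding patch over $[-2L',2L']^n$.

The resulting boundary $\Gamma$ is connected and smooth except at the origin. Near the origin it is an $M$-Lipschitz graph. Its measure in any ball of radius $\rho$ is at most $C\rho^n$, with $C$ independent of the choice of patches.

### Approximate eigenvectors

Fix a chosen $\lambda$. Dilate and translate $\Gamma$ so that its $j$th patch for this $\lambda$ returns to its original size and position. Let $\psi_j$ be the density represented by $\phi_j=\chi_L\beta_j$.

Over $[-L',L']^n$, the boundary is the graph of $f_j(x_1)$, so Lemma 5 applies there exactly. On the rest of the boundary, $|X|\ge L'$ and

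$$|D'\psi_j(X)|\le C\|\phi_j\|_{L^1}|X|^{-n}.$$

The $L^p$ norm of this tail is at most $C_p\|\phi_j\|_{L^1}(L')^{-n(1-1/p)}$. We require $L'$ to be so large that this is at most $L^{n/p-1/4}$ for $p\in I_j$. This requirement does not involve the other patches. Therefore

$$2k(D'-\lambda)\psi_j=-\chi_Lf_j'\,\frac{dx}{d\sigma}+\tilde e_j,\qquad\|\tilde e_j\|_{L^p}\le CL^{n/p-1/4}\quad(p\in I_j),\tag{13}$$

where the first term is supported on the patch and $C$ is independent of $j$.

**Parts (a) and (b).** Fix $p\in(1,\infty)$ with $p\ge q$. For large $j$, the right side of (13) has $L^p$ norm at most $CL^{n/p}$. On the other hand,

$$\|\psi_j\|_{L^p}\ge c_0L^{n/p}\|\beta_j\|_{L^p(\mathbb T)}.$$

Ratios of $L^p$ norms are unchanged by dilation. So Proposition 4 gives, on $\Gamma$ itself,

$$\|(D'-\lambda)\psi_j\|_{L^p(\Gamma)}\big/\|\psi_j\|_{L^p(\Gamma)}\to0.$$

The supports shrink to a point, so the normalised $\psi_j$ tend weakly to zero. A Fredholm operator has a left inverse modulo compact operators, and hence admits no such sequence. Thus

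$$\lambda\in\sigma_e(D';L^p)=\sigma_e(D;L^{p/(p-1)}).$$

Case I gives all exponents in $(1,2]$ for $D$, and Case II gives all exponents in $(1,\infty)$. Since essential spectra are closed, (a) and (b) follow. For the last sentence of (a), note that when $\lambda=iy$ we have $\gamma=0$, and (1) reads $\nu^2-1<y^{-2}$.

**Part (c).** Take $\lambda=\lambda_0$ and $0<s<s_0\le\frac14$. Define $p_s>1$ by $n/p_s=n/2+s$.

We have the Sobolev embeddings $L^{p_s}(\mathbb R^n)\subset\dot H^{-s}(\mathbb R^n)$ and $L^{p_s}(\Gamma)\subset H^{-s}(\Gamma)$. For densities supported on the graph over $[-1,1]^n$, the norms $\|\psi\|_{H^{-s}(\Gamma)}$ and $\|\phi\|_{\dot H^{-s}(\mathbb R^n)}$ are equivalent, since $s<n/2$. The $L^{p_s}$ and $\dot H^{-s}$ norms scale identically. We may therefore estimate the terms of (13) in these two norms, in the dilated coordinates.

For large $j$, we have $\|\tilde e_j\|_{L^{p_s}}\le CL^{n/2}$. Writing $\chi_Lf_j'=\partial_1(\chi_Lf_j)-f_j\,\partial_1\chi_L$ gives

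$$\|\chi_Lf_j'\|_{\dot H^{-s}}\le C\|\chi_Lf_j\|_{H^1}+C\|f_j\,\partial_1\chi_L\|_{L^{p_s}}\le CL^{n/2}.$$

By interpolation, and because $\|\beta_j\|\le\|\beta_j'\|$,

$$\|\phi_j\|_{\dot H^{-s}}\ge\|\phi_j\|_{L^2}^{1+s}\,\|\nabla\phi_j\|_{L^2}^{-s}\ge c_0L^{n/2}\|\beta_j\|^{1+s}\|\beta_j'\|^{-s}.$$

By (12), the $\psi_j$ are approximate eigenvectors of $D'$ in $H^{-s}(\Gamma)$. After normalisation they tend weakly to zero, since no nonzero element of $H^{-s}$ is supported at a point.

Hence $\lambda_0\in\sigma_e(D';H^{-s})=\sigma_e(D;H^s)$. By Section 2, this set also equals $\sigma_e(D;H^{1-s})$. ∎

## 7. What remains open

The conjectured bound holds for all Lipschitz domains on $H^s$ when $\frac14\le s\le\frac34$, and it fails for $s$ near $0$ and $1$. We do not determine the exact threshold, and we do not claim that $\frac14$ is sharp. Nor do we settle the $L^2$ conjecture within the narrower class of locally dilation-invariant boundaries studied in [2].

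## References

[1] H. Ammari, H. Kang, *Polarization and Moment Tensors*, Springer, 2007.

[2] S. N. Chandler-Wilde, R. Hagger, K.-M. Perfekt, J. A. Virtanen, On the spectrum of the double-layer operator on locally-dilation-invariant Lipschitz domains, *Numer. Math.* 153 (2023); arXiv:2301.12208.

[3] S. N. Chandler-Wilde, E. A. Spence, Coercivity, essential norms, and the Galerkin method for second-kind integral equations on polyhedral and Lipschitz domains, *Numer. Math.* 150 (2022).

[4] T. Chang, K. Lee, Spectral properties of the layer potentials on Lipschitz domains, *Illinois J. Math.* 52 (2008), 463–472.

[5] M. G. Krein, M. A. Rutman, Linear operators leaving invariant a cone in a Banach space, *Uspekhi Mat. Nauk* 3 (1948).

[6] R. R. Coifman, A. McIntosh, Y. Meyer, L'intégrale de Cauchy définit un opérateur borné sur $L^2$ pour les courbes lipschitziennes, *Ann. of Math.* 116 (1982), 361–387.

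[7] M. J. Colbrook, S. Sadeghi, A counterexample to Kenig's conjecture for the Laplace double-layer operator, arXiv:2609.07947 (2026).

[8] J. Elschner, The double layer potential operator over polyhedral domains I, *Appl. Anal.* 45 (1992).

[9] L. Escauriaza, E. B. Fabes, G. Verchota, On a regularity theorem for weak solutions to transmission problems with internal Lipschitz boundaries, *Proc. Amer. Math. Soc.* 115 (1992).

[10] E. Fabes, M. Sand, J. K. Seo, The spectral radius of the classical layer potentials on convex domains, in *Partial Differential Equations with Minimal Smoothness and Applications*, Springer, 1992.

[11] C. E. Kenig, *Harmonic Analysis Techniques for Second Order Elliptic Boundary Value Problems*, CBMS 83, AMS, 1994.

[12] D. Khavinson, M. Putinar, H. S. Shapiro, Poincaré's variational problem in potential theory, *Arch. Ration. Mech. Anal.* 185 (2007).

[13] V. C. Le, K. Cools, Boundary element methods for the magnetic field integral equation on polyhedra, arXiv:2405.11071 (2024).

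[14] I. Mitrea, Spectral radius properties for layer potentials associated with the elastostatics and hydrostatics equations in nonsmooth domains, *J. Fourier Anal. Appl.* 5 (1999).

[15] I. Mitrea, W. Tucker, Some counterexamples for the spectral-radius conjecture, *Differential Integral Equations* 16 (2003), 1409–1439.

[16] T. J. Ransford, The spectrum of an interpolated operator and analytic multivalued functions, *Pacific J. Math.* 121 (1986).

[17] J. D. Stafney, Set approximation by lemniscates and the spectrum of an operator on an interpolation space, *Pacific J. Math.* 60 (1975), 253–265.

[18] O. Steinbach, W. L. Wendland, On C. Neumann's method for second-order elliptic systems in domains with non-smooth boundaries, *J. Math. Anal. Appl.* 262 (2001).

[19] G. Verchota, Layer potentials and regularity for the Dirichlet problem for Laplace's equation in Lipschitz domains, *J. Funct. Anal.* 59 (1984).
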